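\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts, amsthm}
\usepackage[margin=0.8 in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diver}{div}

\title{Yau type Liouville theorem with spectral Ricci curvature condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harmonic function, Spectral Ricci curvature, Conformal type, Stable minimal hypersurface}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that bounded harmonic functions are constant on every complete $n$-manifold with $-\gamma\Delta+\Ric\geq 0$, in the sharp range $\gamma<\frac{4}{n-1}$. In the same range, a Sobolev inequality and a form bound on the negative part of $\Ric$ imply conformal parabolicity.
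\end{abstract}
\maketitle

\section{Introduction}

A basic problem of geometric analysis is to decide which curvature conditions rule out harmonic functions. Let $(M^n,g)$ be complete, connected and noncompact. When $\Ric\geq0$, Yau \cite{Yau} showed that every positive harmonic function is constant. If $M$ also has a minimal positive Green function $G$ and $n\geq3$, Colding \cite{Col} found the sharp gradient estimate
\begin{equation}\label{colding}
|\nabla G|\leq A_n G^{\frac{n-1}{n-2}},
\end{equation}
where $A_n$ is the constant that gives equality on $\mathbb R^n$.

Many natural manifolds, such as stable minimal hypersurfaces, have nonnegative Ricci curvature only in a spectral sense. Write $\rho(x)$ for the lowest eigenvalue of $\Ric$ at $x$. For $\gamma>0$, the condition is
\begin{equation}\label{spectral}
\int_M \gamma|\nabla\phi|^2+\rho\,\phi^2\geq0\quad\text{for all }\phi\in C_c^\infty(M).
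\end{equation}
It becomes weaker as $\gamma$ grows. It follows from a form bound on $\rho_0=\max\{-\rho,0\}$,
\begin{equation}\label{formbound}
\int_M\rho_0\,\phi^2\leq\gamma\int_M|\nabla\phi|^2\quad\text{for all }\phi\in C_c^\infty(M).
\end{equation}
For surfaces, Fischer-Colbrie and Schoen \cite{FCS} proved that \eqref{spectral} with $\gamma\leq1$ forces parabolic conformal type, and hence the Liouville property. They asked for the optimal constant, and Castillon \cite{Cas} showed that the answer is $\gamma<4$.

In higher dimensions, Li and Wang \cite{LW} studied the ends of $M$ under conditions of this kind, and Antonelli and Xu \cite{AX} obtained spectral versions of the Bonnet--Myers and Bishop theorems. By Antonelli--Pozzetta--Xu \cite{APX} and Catino--Mari--Mastrolia--Roncoroni \cite{CMMR}, a manifold with two ends splits if \eqref{spectral} holds with $\gamma<\frac4{n-1}$. Cabr\'e--Catino--Mari--Mastrolia--Roncoroni \cite{CCMMR} extended \eqref{colding} to spectral bounds. For the Liouville property, the best result we know is that of Carron \cite[\S2.1]{Car26}: positive harmonic functions are constant if \eqref{formbound} holds with
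$$\gamma<\frac1{n-2}.$$
The proof passes to a conformal weighted manifold with nonnegative Bakry--\'Emery curvature of finite dimension \cite{CMT, CMMR}. That dimension becomes infinite at $\gamma=\frac1{n-2}$.

We determine the optimal constant for bounded harmonic functions in every dimension.

\begin{theorem}\label{main1}
Let $(M^n,g)$, $n\geq3$, be complete and satisfy \eqref{spectral} for some $\gamma<\frac4{n-1}$. Then every bounded harmonic function on $M$ is constant.
\end{theorem}

For manifolds with a Sobolev inequality
\begin{equation}\label{Sobolev}
\|\phi\|_{\frac{2n}{n-2}}\leq C_s\|\nabla\phi\|_2\quad\text{for all }\phi\in C_c^\infty(M),
\end{equation}
we also determine the conformal type. We call $M$ \emph{conformally parabolic} if there are $\phi_k\in C_c^\infty(M)$ with $\phi_k\to1$ locally uniformly and $\int_M|\nabla\phi_k|^n\to0$.

\begin{theorem}\label{main2}
Let $(M^n,g)$, $n\geq3$, be complete and satisfy \eqref{Sobolev}, and \eqref{formbound} for some $\gamma<\frac4{n-1}$. Then
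\begin{enumerate}
\item the heat kernel satisfies $K_t(x,x)\geq c(n,\gamma,C_s)\,t^{-n/2}$ for all $x\in M$ and $t>0$;
\item $M$ is conformally parabolic;
\item every positive harmonic function on $M$ is constant.
\end{enumerate}
\end{theorem}

Heat kernel and volume estimates under \eqref{Sobolev} and conditions of Kato type were obtained earlier by Carron \cite{Car19, Car20}. The two theorems have the following consequences.

\begin{corollary}\label{cor1}
Under the assumptions of Theorem \ref{main1}, $\pi_1(M)$ is amenable. In particular, for $3\leq n\leq5$, a complete two-sided stable minimal hypersurface $M^n$ in any manifold of nonnegative sectional curvature has amenable fundamental group and no nonconstant bounded harmonic function.
\end{corollary}

Schoen and Yau \cite{SY} proved the last statement for harmonic functions of finite energy. Recall that a minimal hypersurface of $\mathbb R^{n+1}$ is $\delta$-stable if $\delta\int|A|^2\phi^2\leq\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty$.

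\begin{corollary}\label{cor2}
Let $n\geq3$. A complete minimal immersion $M^n\to\mathbb R^N$ satisfying \eqref{formbound} for some $\gamma<\frac4{n-1}$ has Euclidean area growth. This applies to complete $\delta$-stable hypersurfaces with $\delta>\frac{(n-1)^2}{4n}$. If $\delta>\frac{n(n-2)}{4(n-1)}$, such a hypersurface is a hyperplane.
\end{corollary}

With $\delta=1$ this gives one proof of the stable Bernstein theorems in $\mathbb R^4$, $\mathbb R^5$ and $\mathbb R^6$, which are due to Chodosh--Li \cite{CL}, Chodosh--Li--Minter--Stryker \cite{CLMS} and Mazet \cite{Maz}. It does not cover $\mathbb R^7$, for which see Hong--Li--Wang \cite{HLW}. For hypersurfaces with $n=3,4$, the corollary is contained in the work of Cheng and Wei \cite{CW}. For $n=5$ it lowers their constant $\frac{21}{22}$ to $\frac45$ for area growth and to $\frac{15}{16}$ for flatness.

Our starting point is the method of Ramos Oliv\'e, Seto, Wei and Zhang \cite{RSWZ}, which goes back to Zhang and Zhu \cite{ZZ}. They estimate $J|\nabla u|^2$ in place of $|\nabla u|^2$. The weight $J$ is a negative power of a solution $w$ of a Schr\"odinger equation, chosen so that $J$ cancels the curvature term of the Bochner formula. In their setting $J$ is uniformly close to $1$, while under \eqref{spectral} there is no uniform bound for $J$. We therefore let it depend on two points, by taking for $w$ the Green function of the Schr\"odinger operator. We then use the gradient estimate at a fixed point while \emph{the pole} moves to infinity. Since $w$ is symmetric, all that is needed is an integral bound in the pole variable, and this bound holds for $\gamma<\frac4{n-1}$.

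\begin{remark}
Both theorems are sharp. Hyperbolic space satisfies \eqref{Sobolev}, it has $\rho=-(n-1)$, and the bottom of its spectrum is $\frac{(n-1)^2}4$. So it satisfies \eqref{formbound} with $\gamma=\frac4{n-1}$, and every conclusion of the two theorems fails for it.
\end{remark}

\begin{remark}
No Bishop type volume bound is available, even for small $\gamma$ (compare \cite{Car20}). For $n\geq4$ and small $a>0$, consider $g=|dx|^2+(1+|x|^2)^a ds^2$ on $\mathbb R^{n-1}\times\mathbb R$. Then $|\Ric|\leq Ca|x|^{-2}$, so Hardy's inequality gives \eqref{formbound} with $\gamma=O(a)$. But the ball of radius $2R$ about the origin contains $\{|x|<R,\ |s|<R\}$, which has volume at least $cR^{n+a}$.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{main1} extends to positive harmonic functions in the full range, or whether parts (1) and (2) of Theorem \ref{main2} hold under \eqref{spectral} alone.
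\end{remark}

We construct and estimate the auxiliary function in \S\ref{estimates}, and prove the gradient estimate in \S\ref{gradient}. Theorems \ref{main1} and \ref{main2} are proved in \S\ref{proof1} and \S\ref{proof2}, and the corollaries in \S\ref{corollaries}. The appendix, \S\ref{appendix}, contains the proof of an integral inequality used in \S\ref{proof2}.

\section{Estimates on the auxiliary function}\label{estimates}

From now on $n\geq3$, $\gamma<\frac4{n-1}$ and
$$p:=\frac{n-1}{n-2}.$$
We put $V=-\rho$ for Theorem \ref{main1} and $V=\rho_0$ for Theorem \ref{main2}. In both cases $V$ is locally Lipschitz,
\begin{equation}\label{V}
\Ric\geq-Vg,\qquad\text{and}\qquad\int V\phi^2\leq\gamma\int|\nabla\phi|^2
\end{equation}
for all compactly supported $\phi\in W^{1,2}$. We will work with the operator
$$L:=\Delta+\frac Vp.$$

On a compact or parabolic manifold bounded harmonic functions are constant, so we assume that $G$ exists. Fix an exhaustion $\Omega_j$ of $M$ by smooth bounded domains. Their Dirichlet Green functions $G_j$, extended by zero, increase to $G$. Write
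$$G_x=G(x,\cdot),\qquad F_x=|\nabla\log G_x|,\qquad S_{x,t}=\{t\leq G_x\leq2t\}.$$
The function $G_x$ is bounded outside any neighborhood of $x$, and
\begin{equation}\label{energy}
\int_{\{G_x<t\}}|\nabla G_x|^2\leq t.
\end{equation}
The same bound holds for $G_j$. Fix a smooth $\chi:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $\eta_{x,t}:=\chi(G_x/t)$ is smooth, and
\begin{equation}\label{cutoff}
|\nabla\eta_{x,t}|^2+|\Delta\eta_{x,t}|\leq CF_x^2\,\mathbf 1_{S_{x,t}}.
\end{equation}
We will use two Hardy inequalities. For compactly supported $\psi\in W^{1,2}$ and smooth $h$ with $|h|\leq1$,
\begin{equation}\label{Hardy}
\int F_x^2\psi^2\leq4\int|\nabla\psi|^2,\qquad \int|\nabla h|^2\psi^2\leq4\int|\nabla\psi|^2+2\int|\Delta h|\psi^2.
\end{equation}
They follow by integrating $\psi^2\Delta\log G_x$ and $\psi^2h\Delta h$ by parts.

The next proposition is a standard Caccioppoli inequality. We include the proof because the range of exponents is essential.

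\begin{proposition}\label{caccioppoli}
Let $p\leq s\leq n-1$. On an open set $U$, let $\phi\geq0$ be locally Lipschitz with $L\phi\geq-f$ weakly, where $f\geq0$ is locally bounded. Let $\eta\geq0$ be locally Lipschitz, with $\eta\phi$ compactly supported in $U$. Then
\begin{equation}\label{cacc}
\int|\nabla(\eta\phi^{s/2})|^2\leq C(n,\gamma)\int\left(\phi^s|\nabla\eta|^2+\eta^2\phi^{s-1}f\right).
\end{equation}
\end{proposition}

\begin{proof}
The exponents $p$ and $n-1$ are conjugate, so
\begin{equation}\label{threshold}
1\geq\beta:=\frac{4(s-1)}{s^2}\geq\frac4{(n-1)p}>\frac\gamma p.
\end{equation}
Let $m=\max\{\phi,\epsilon\}$ and $z=\phi\,m^{s/2-1}$. Considering $\{\phi>\epsilon\}$ and $\{\phi\le\epsilon\}$ separately, we have almost everywhere
$$\langle\nabla\phi,\nabla(\phi\,m^{s-2})\rangle\geq\beta|\nabla z|^2,\qquad\phi\,m^{s-2}|\nabla\phi|\leq2z|\nabla z|.$$
Testing with $\eta^2\phi\,m^{s-2}$ and applying \eqref{V} to $\eta z$ gives
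$$\beta\int\eta^2|\nabla z|^2\leq4\int\eta z|\nabla\eta||\nabla z|+\frac\gamma p\int|\nabla(\eta z)|^2+\int\eta^2\phi\,m^{s-2}f.$$
By \eqref{threshold} and Young's inequality, the terms containing $\nabla z$ on the right can be absorbed. Now let $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{wbounds}
The operator $-L$ has a symmetric positive Green function $w(x,y)$. Put $w_x=w(x,\cdot)$. For every ball $B$ centered at $x$ and every bounded harmonic function $h$,
\begin{equation}\label{tail}
\int_{M\setminus B}w_x^p\left(F_x^2+|\nabla h|^2\right)<\infty.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{V} we have $-L\geq(1-\gamma/p)(-\Delta)$ as quadratic forms, and $\gamma<p$ by \eqref{threshold}. So the Dirichlet Green functions $w_j$ of $-L$ on $\Omega_j$ exist. They are positive and symmetric, and they increase with $j$. For $0\leq f\in C_c^\infty(M)$, the inequality of forms gives
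$$\iint w_j(x,y)f(x)f(y)\leq(1-\gamma/p)^{-1}\iint G(x,y)f(x)f(y)<\infty.$$
By the local Harnack inequality, $w_j$ converges to a Green function $w$.

Let $\eta$ vanish near $x$ and equal $1$ outside $B$. Extended by zero, $w_j(x,\cdot)$ is a subsolution of $L$ on $M\setminus\{x\}$. Proposition \ref{caccioppoli} with $s=p$ bounds the Dirichlet energy of $\eta\,w_j(x,\cdot)^{p/2}$ independently of $j$. Use this function in \eqref{Hardy} and let $j\to\infty$.
\end{proof}

Our auxiliary function is $J:=w^{-2p}$. Off the diagonal it solves, in each variable,
$$\Delta J-\tau\frac{|\nabla J|^2}J-2VJ=0,\qquad\tau=1+\frac1{2p}.$$
This is the equation used in \cite{RSWZ}, with their parameter $\sigma$ equal to $0$.

\section{Sharp gradient estimate}\label{gradient}

We first show that $J|\nabla G|^2\leq A_n^2$. Sharp estimates of this type under spectral bounds are due to \cite{CCMMR}. We give a proof in the form and range that we need.

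\begin{proposition}\label{gradientestimate}
For all $x\neq y$,
\begin{equation}\label{grad}
|\nabla_xG(x,y)|\leq A_n\,w(x,y)^p.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\Delta u=\epsilon|\nabla u|$ for a constant $\epsilon\geq0$. Where $\nabla u\neq0$, the function $u$ is smooth. There put $e_1=\nabla u/|\nabla u|$ and $\omega=\Hess u(e_1,e_1)/|\nabla u|$. The Bochner formula gives
\begin{align*}
\Delta\log|\nabla u|&\geq-V+\epsilon\omega+\frac{|\Hess u|^2-2|\nabla|\nabla u||^2}{|\nabla u|^2}\\
&\geq-V+\epsilon\omega-\omega^2+\frac{(\epsilon-\omega)^2}{n-1}\geq-V-\frac{\omega^2}p+\frac{n-3}{n-1}\epsilon\omega.
\end{align*}
Since $|\omega|\leq|\nabla\log|\nabla u||$, it follows that
\begin{equation}\label{subsolution}
L|\nabla u|^{1/p}\geq0\ \text{ on }\{\nabla u\neq0\},\quad\text{if }\epsilon=0\text{ or }n=3.
\end{equation}
For $\epsilon=0$ this is the usual consequence of the refined Kato inequality, as in \cite{LW}.

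Fix $y$ and $a>A_n^{1/p}$. At $y$, the functions $G_y$, $|\nabla G_y|$ and $w_y$ have the same leading singularities as in $\mathbb R^n$. So there is a small ball $B$ centered at $y$ such that $|\nabla G_y|^{1/p}<aw_y$ on $\overline{2B}\setminus\{y\}$.

\medskip
\noindent{\bf Claim:} Let $u$ be $C^2$ near $M\setminus2B$ and satisfy $L|\nabla u|^{1/p}\geq0$ on $\{\nabla u\neq0\}$. Suppose that $|\nabla u|^{1/p}<aw_y$ on $\partial(2B)$, and that $|\nabla u|^{s/p}$ is integrable on $M\setminus2B$ for some $s\in[p,n-1]$. Then $|\nabla u|^{1/p}\leq aw_y$ on $M\setminus2B$.

Indeed, let $\phi=(|\nabla u|^{1/p}-aw_y)_+$, extended by zero to $2B$. It vanishes near the critical points of $u$, so it is a locally Lipschitz subsolution of $L$ on $M$. It also lies in $L^s$. Apply \eqref{cacc} with cutoffs that equal $1$ on $B(y,R)$ and have gradient at most $1/R$. As $R\to\infty$ we find that $\phi$ is constant, hence zero.

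\medskip
If $n\geq4$ then $2p\leq n-1$. By \eqref{energy}, the Claim applies to $u=G_y$ with $s=2p$.

If $n=3$ then $s=p=2$, and we need $\nabla u\in L^1$. We obtain this by approximation. For $0<\epsilon<1$ and large $j$, solve
$$\Delta u_{\epsilon,j}=\epsilon|\nabla u_{\epsilon,j}|\ \text{ in }\Omega_j\setminus\overline B,\qquad u_{\epsilon,j}=G_y\ \text{ on }\partial B,\qquad u_{\epsilon,j}=0\ \text{ on }\partial\Omega_j.$$
The right side is a Lipschitz function of the gradient, so there is a unique $C^{2,\alpha}$ solution. By the maximum principle, $0\leq u_{\epsilon,j}\leq G_y$. The outer normal derivative on $\partial\Omega_j$ is nonpositive, so the divergence theorem and interior estimates give
$$\epsilon\int_{\Omega_j\setminus2B}|\nabla u_{\epsilon,j}|\leq\int_{\partial(2B)}|\nabla u_{\epsilon,j}|\leq C.$$
As $j\to\infty$, these solutions increase to a solution $u_\epsilon\leq G_y$ with $\nabla u_\epsilon\in L^1(M\setminus2B)$. For fixed $j$ we have $\lim_{\epsilon\to0}u_{\epsilon,j}\geq G_j(y,\cdot)$. Hence $u_\epsilon\to G_y$ as $\epsilon\to0$, and the convergence is in $C^1_{loc}(M\setminus\overline B)$. For small $\epsilon$ the Claim applies to $u_\epsilon$, by \eqref{subsolution}, and we pass to the limit.

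In both cases $|\nabla G_y|^{1/p}\leq aw_y$ on $M\setminus\{y\}$. Let $a\to A_n^{1/p}$.
\end{proof}

We now integrate \eqref{grad} over the pole, keeping $x$ fixed.

\begin{proposition}\label{representation}
Let $x\in M$ and $f\in C^\infty(M)$. Suppose that $|f|\leq CG_x$ and $\int G_x|\Delta f|<\infty$. Then $f=-\int G(\cdot,y)\Delta f(y)\,dy$, and
\begin{equation}\label{rep}
|\nabla f|(x)\leq A_n\int w_x^p\,|\Delta f|.
\end{equation}
\end{proposition}

\begin{proof}
By the local Harnack inequality, $f_0=f+\int G(\cdot,y)\Delta f(y)\,dy$ is well defined and harmonic. The maximum principle on $\Omega_j$ gives
$$|f_0|\leq C(G-G_j)(x,\cdot)+\int(G-G_j)(\cdot,y)|\Delta f(y)|\,dy.$$
The right side tends to $0$, so $f_0=0$. For $x'$ near $x$ and $y$ outside a fixed neighborhood of $x$, we have $|\nabla_{x'}G(x',y)|\leq CG(x,y)$. So we may differentiate under the integral sign, and \eqref{rep} follows from \eqref{grad}.
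\end{proof}

\section{Proof of Theorem \ref{main1}}\label{proof1}

Let $h$ be harmonic with $|h|\leq1$, and fix $x\in M$. Put $f=\eta_{x,t}h$. Then $f=h$ near $x$ and $|f|\leq G_x/t$. By \eqref{cutoff},
$$|\Delta f|\leq C\left(F_x^2+|\nabla h|^2\right)\mathbf 1_{S_{x,t}},$$
with $C$ independent of $t$. The right side is integrable. For the first term this follows from \eqref{energy}, and for the second from \eqref{Hardy} with $\psi=\min\{G_j(x,\cdot),t\}$. So Proposition \ref{representation} applies and gives
$$|\nabla h|(x)\leq C\int_{S_{x,t}}w_x^p\left(F_x^2+|\nabla h|^2\right).$$
Take $t=4^{-k}$. The sets $S_{x,t}$ are then disjoint, and for large $k$ they avoid $B(x,1)$. By \eqref{tail}, the right side tends to $0$ as $k\to\infty$. Hence $\nabla h(x)=0$. \qed

\section{Proof of Theorem \ref{main2}}\label{proof2}

In this section $V=\rho_0\geq0$, and constants $C,c>0$ depend only on $n,\gamma,C_s$. The hypotheses are invariant under scaling of the metric. It is well known \cite{Dav} that \eqref{Sobolev} implies
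\begin{equation}\label{upper}
K_t(x,y)\leq Ct^{-n/2},\qquad G(x,y)\leq Cd(x,y)^{2-n},\qquad\vol\{G_x\geq t\}\leq Ct^{-\frac n{n-2}}.
\end{equation}
The last bound is \eqref{Sobolev} applied to $\min\{G_j(x,\cdot),t\}$. Since $M$ is complete, \eqref{V} and \eqref{Hardy} extend to $W^{1,2}(M)$.

The plan is to make \S\ref{proof1} quantitative, with an error given by a potential $Y$ of the curvature. This yields a heat kernel lower bound at points where $Y$ is not large. It also yields enough continuity to carry that bound to every point.

We need the following integral substitute for the Li--Yau estimate \cite{LY}. It is proved in \S\ref{appendix}.

\begin{proposition}\label{liyau}
Under \eqref{V}, every smooth $u>0$ satisfies
$$\int|\nabla u|^nu^{1-n}\leq C(n,\gamma)\int\left(u+|\Delta u|^nu^{1-n}\right).$$
\end{proposition}

Let $P_t$ be the heat semigroup. Fix $\zeta=\zeta_0^n$, where $\zeta_0\geq0$ is smooth and supported in $(1,2)$, and $\int\zeta=1$. Define
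$$U_T=\int_1^2\zeta(\sigma)P_{\sigma T}\,d\sigma,$$
and let $u_T(x,y)$ be its kernel. Then $T\Delta U_T=-\int\zeta'(\sigma)P_{\sigma T}\,d\sigma$. By H\"older's inequality,
$$\int_M|T\Delta u_T|^nu_T^{1-n}\,dy\leq\int_1^2|n\zeta_0'|^n.$$
So Proposition \ref{liyau} and scaling give, for every $x$,
\begin{equation}\label{fisher}
\int|\nabla_y\log u_T|^n\,u_T\,dy\leq CT^{-n/2},\qquad\text{and hence}\qquad\int|\nabla_y\log u_T|^2\,u_T\,dy\leq\frac CT.
\end{equation}
We have $\partial_Tu_T=\Delta\tilde u_T$, where $\tilde u_T$ is defined with $\sigma\zeta(\sigma)$ in place of $\zeta(\sigma)$. The kernel $\tilde u_T$ also satisfies \eqref{fisher}. In particular $\nabla\tilde u_T$ and $\Delta\tilde u_T$ are integrable. So $U_T1$ does not depend on $T$, which means that $P_t1=1$. We also record that, for $f\geq0$,
\begin{equation}\label{average}
\int_T^{2T}P_tf\,dt\leq2\int_{T/2}^{2T}U_sf\,ds.
\end{equation}

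\begin{proposition}\label{Ybounds}
For $0<\theta<\frac12$, let $Y=\int_0^\infty t^{-\theta}P_tV\,dt$. Then $U_T(Y^2)\leq C_\theta T^{-2\theta}$ on $M$ for all $T>0$.
\end{proposition}

\begin{proof}
Applying \eqref{V} to $\sqrt{u_T(x,\cdot)}$ and using \eqref{fisher}, we get $U_TV\leq C/T$ on $M$. For $j\in\mathbb Z$ let $k_j=\int_{2^j}^{2^{j+1}}P_tV\,dt$. Then $k_j\leq C$ by \eqref{average}. Since $U_T$ commutes with $P_t$, we also have $U_Tk_j\leq C2^j/T$. By Minkowski's inequality,
$$\left(U_T(Y^2)\right)^{1/2}\leq\sum_j2^{-j\theta}\left(U_T(k_j^2)\right)^{1/2}\leq C\sum_j2^{-j\theta}\min\{1,2^j/T\}^{1/2}\leq C_\theta T^{-\theta}.\qedhere$$
\end{proof}

\begin{proposition}\label{quantitative}
There is $\theta=\theta(n,\gamma)\in(0,\frac12)$ with the following property. For $r>0$ put $Z_r=r^{-1}+r^{2\theta-1}Y$. Then for every $x\in M$ and every smooth $\phi$,
\begin{align}
\int_{S_{x,r^{2-n}}}G_xF_x^3&\leq CZ_r(x),\label{shell}\\
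|\nabla\phi|(x)&\leq CZ_r(x)\left(\|\phi\|_\infty+r^2\|\Delta\phi\|_\infty\right).\label{lipschitz}
\end{align}
\end{proposition}

\begin{proof}
By scaling we may take $r=1$. We may also assume that $Y(x)<\infty$ and that $\|\phi\|_\infty+\|\Delta\phi\|_\infty\leq1$. We omit the subscript $x$. Let $\alpha=\frac{1-2\theta}{n-2}$, which is small when $\theta$ is close to $\frac12$.

\medskip
\noindent{\bf Claim 1:} $\int VG^{p-\alpha}\leq CY(x)$.

By \eqref{upper}, $G\leq\int_0^TK_t\,dt+CT^{1-n/2}$. At a given point, choose $T$ so that the last term equals $G/2$. Then $G\leq2T^\theta\int_0^\infty t^{-\theta}K_t\,dt$. Since $p-\alpha=1+\frac{2\theta}{n-2}$, this says that $G^{p-\alpha}\leq C\int_0^\infty t^{-\theta}K_t\,dt$. Now integrate against $V$.

\medskip
\noindent{\bf Claim 2:} Let $\eta=\max\{G,1\}^{-\alpha/2}$ and $\Psi=\eta\,(w-G)^{p/2}$. If $\alpha$ is small, then
$$\int|\nabla\Psi|^2+\int F^2\Psi^2+\|\Psi\|_{\frac{2n}{n-2}}^2\leq CY(x).$$

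Since $V\geq0$, the function $z=w_j-G_j$ is nonnegative. It satisfies $Lz\geq-VG$ weakly on $M\setminus\{x\}$. Near $x$ we have $\Delta z=O(d^{2-n})$, so $z=O(d^{3-n})$. We apply \eqref{cacc} with $s=p$, multiplying $\eta$ by a cutoff that vanishes on $B(x,\epsilon)$. That cutoff contributes $O(\epsilon^{n-2-(n-3)p})=O(\epsilon^{1/(n-2)})$, which tends to $0$. Since $|\nabla\eta|\leq\alpha F\eta$, the function $\Psi_j=\eta z^{p/2}$ satisfies
$$\int|\nabla\Psi_j|^2\leq C\alpha^2\int F^2\Psi_j^2+C\left(\int V\Psi_j^2\right)^{1-\frac1p}\left(\int V\eta^2G^p\right)^{\frac1p},$$
where $C=C(n,\gamma)$ and the right side is finite. Fix $\alpha$ so small that \eqref{Hardy} absorbs the first term. Then \eqref{V} and Claim 1 give $\int|\nabla\Psi_j|^2\leq CY(x)$. Apply \eqref{Hardy} and \eqref{Sobolev}, and let $j\to\infty$.

\medskip
Now put $\psi=(1+\Psi)\eta_{x,1/2}$. Its support has volume at most $C$. By Claim 2, \eqref{energy} and \eqref{cutoff}, we have $\|\psi\|_{W^{1,2}}^2\leq CZ_1(x)$. On $S=S_{x,1}$ we have $w^p\leq C\psi^2$. So \eqref{Hardy} gives
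\begin{equation}\label{shell2}
\int_Sw^p\left(F^2+|\nabla\phi|^2\right)\leq CZ_1(x).
\end{equation}
Since $GF=|\nabla G|\leq A_nw^p$, this proves \eqref{shell}.

On $\{G\geq1\}$ we have $w^p\leq C(G^p+G^\alpha\Psi^2)$. Both $p$ and $\alpha n/2$ are less than $\frac n{n-2}$. So \eqref{upper}, H\"older's inequality and Claim 2 give $\int_{\{G\geq1\}}w^p\leq CZ_1(x)$. Finally, $f=\eta_{x,1}\phi$ satisfies
$$|\Delta f|\leq C\left(F^2+|\nabla\phi|^2\right)\mathbf 1_S+\mathbf 1_{\{G\geq1\}},$$
and $G\leq w^p$ on $\{G\geq1\}$. So Proposition \ref{representation} applies, and with \eqref{shell2} it gives \eqref{lipschitz}.
\end{proof}

We fix this $\theta$, and prove the three parts of the theorem in order.

\begin{proof}[Proof of (1)]
For $a>0$ define
$$\Theta_a(x)=\int\left(u_1(x,y)-a\right)_+dy=\max_E\left(U_1\mathbf 1_E(x)-a\vol(E)\right)\in[0,1],$$
where $E$ runs over the sets of finite volume. As in the study of the pointed Nash entropy \cite{Bam}, we look at the dependence on the base point.

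\medskip
\noindent{\bf Claim 1:} $|U_s\Theta_a-\Theta_a|\leq Cs^{\frac12-\theta}$ for $s\leq1$, with $C$ independent of $a$.

The functions $U_1\mathbf 1_E$ and their Laplacians are uniformly bounded, so $\Theta_a$ is locally Lipschitz. Where it is differentiable, its gradient is that of $U_1\mathbf 1_E$ for a maximizing $E$. So $|\nabla\Theta_a|\leq C(1+Y)$ by \eqref{lipschitz}. We have $\tilde u_s\leq2u_s$. By the Cauchy--Schwarz inequality, \eqref{fisher} and Proposition \ref{Ybounds},
$$|\partial_sU_s\Theta_a|=\left|\int\Theta_a\Delta\tilde u_s\right|\leq\int|\nabla\tilde u_s||\nabla\Theta_a|\leq Cs^{-\frac12}(1+s^{-\theta}).$$
The integration by parts is allowed because $\Theta_a\nabla\tilde u_s$ is integrable. Now integrate in $s$.

\medskip
\noindent{\bf Claim 2:} For every $\Lambda$ there is $a=a(\Lambda,n,\gamma,C_s)>0$ such that $\Theta_a\geq\frac12$ on $\{Y\leq\Lambda\}$.

Let $Y(x)\leq\Lambda$, $\eta=\eta_{x,r^{2-n}}$ and $S=S_{x,r^{2-n}}$. The formula in Proposition \ref{representation} gives $\eta-P_\sigma\eta=-\int_0^\sigma P_t\Delta\eta\,dt$. The kernel $\int_0^2K_t(x,\cdot)\,dt$ has mass $2$ and is at most $G_x$. Splitting $S$ according to whether $F_x\leq\epsilon$, and using \eqref{shell}, we get
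$$1-U_1\eta(x)\leq C\int_SF_x^2\int_0^2K_t(x,\cdot)\,dt\leq C\epsilon^2+\frac C\epsilon\int_SG_xF_x^3\leq C\epsilon^2+\frac C\epsilon\left(r^{-1}+r^{2\theta-1}\Lambda\right).$$
Choose first $\epsilon$ and then $r$ so that the right side is at most $\frac14$. With $E=\{G_x\geq r^{2-n}\}$, \eqref{upper} gives $\Theta_a(x)\geq\frac34-Car^n$. This proves the claim.

\medskip
Fix $s$ so that the bound in Claim 1 is at most $\frac18$. By Proposition \ref{Ybounds} there is $\Lambda$ with $U_s\mathbf 1_{\{Y\leq\Lambda\}}\geq\frac34$ on $M$. With $a$ as in Claim 2 we get $U_s\Theta_a\geq\frac38$, and so $\Theta_a\geq\frac14$ everywhere. Since $\|K_t(x,\cdot)\|_2$ decreases in $t$,
$$K_2(x,x)=\|K_1(x,\cdot)\|_2^2\geq\|u_1(x,\cdot)\|_2^2\geq a\Theta_a(x)\geq\frac a4.$$
Scaling gives (1).
\end{proof}

For the remaining parts, put $f_{T,x}=T^{n/2}u_T(x,\cdot)$. By (1) and \eqref{upper},
\begin{equation}\label{fT}
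f_{T,x}(x)\geq c_0>0,\qquad f_{T,x}+T|\Delta f_{T,x}|\leq C.
\end{equation}
Elliptic estimates and Theorem \ref{main1} then show:
\begin{equation}\label{limit}
\text{if $T_k\to\infty$ and $x_k\in M$, a subsequence of $f_{T_k,x_k}$ converges in $C^1_{loc}$ to a constant.}
\end{equation}

\begin{proof}[Proof of (2)]
Fix $x$. Along a sequence $T_k\to\infty$, the functions $\phi_k=f_{T_k,x}^{1/n}$ converge in $C^1_{loc}$ to a positive constant. They belong to $W^{1,n}(M)$, and $\int|\nabla\phi_k|^n\leq C$ by \eqref{fisher}. So $\nabla\phi_k\to0$ weakly in $L^n$. By Mazur's lemma, suitable convex combinations of the tails have gradients tending to $0$ in $L^n$. They converge locally uniformly to the same constant. Since $M$ is complete, they can be approximated by functions with compact support.
\end{proof}

\begin{proof}[Proof of (3)]
Fix $x,x'\in M$. We will show that
\begin{equation}\label{martin}
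\liminf_{y\to\infty}\frac{G(x',y)}{G(x,y)}\geq1.
\end{equation}
This is enough. On $\Omega_j$, a positive harmonic function $h$ equals $\int G(\cdot,y)\,d\mu_j(y)$ for a positive measure $\mu_j$ on $\partial\Omega_j$. So \eqref{martin} gives $h(x')\geq h(x)$, and $x,x'$ are arbitrary.

Since $u_T\leq CG/T$, there is $c_1>0$ such that $G(x,y)=c_1T^{1-n/2}$ implies $f_{T,x}(y)\leq c_0/2$. Given $y$, define $T$ by this equation. By \eqref{upper}, $T\to\infty$ as $y\to\infty$.

\medskip
\noindent{\bf Claim:} $K_t(x,y)\leq CT^{-n/2}$ for $t\leq2T$.

Scale so that $T=1$, and let $f=f_{1,x}$. By \eqref{lipschitz}, \eqref{average} and Proposition \ref{Ybounds}, we have $\int_0^sP_t|\nabla f|^2dt\leq Cs^{1-2\theta}$ on $M$ for $s\leq1$. Let $X_t$ be the diffusion generated by $\Delta$. By the Markov property, the $m$-th moment of $\int_0^s|\nabla f|^2(X_t)\,dt$ is at most $m!\,(Cs^{1-2\theta})^m$. Since $|\Delta f|\leq C$, It\^o's formula and the Burkholder--Davis--Gundy inequality give, for every $o\in M$,
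$$\int K_s(o,z)|f(z)-f(o)|^{2m}\,dz\leq C_ms^{m(1-2\theta)}.$$
Every value $f(z)$ differs by at least $c_0/4$ from $f(x)$ or from $f(y)$. Taking $o=x$ and $o=y$, and using \eqref{upper}, we obtain
$$K_{2s}(x,y)=\int K_s(x,z)K_s(y,z)\,dz\leq C_ms^{m(1-2\theta)-\frac n2}.$$
Choosing $m$ large proves the claim.

\medskip
Now $\int_0^\infty u_s\,ds$ is a fixed positive multiple of $G$. By \eqref{limit},
$$\sup_ys^{n/2}|u_s(x,y)-u_s(x',y)|\to0\quad\text{as }s\to\infty.$$
For fixed $\epsilon\in(0,1)$ it follows that, as $y\to\infty$,
$$G(x,y)-G(x',y)\leq C\int_0^{\epsilon T}u_s(x,y)\,ds+C\int_{\epsilon T}^\infty|u_s(x,y)-u_s(x',y)|\,ds\leq(C\epsilon+o(1))T^{1-\frac n2}.$$
Since $G(x,y)=c_1T^{1-n/2}$ and $\epsilon$ is arbitrary, this proves \eqref{martin}.
\end{proof}

\section{Proof of the corollaries}\label{corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
Condition \eqref{spectral} is equivalent to the existence of $v>0$ with $\gamma\Delta v\leq\rho v$ \cite{FCS}. So it lifts to the universal cover, where Theorem \ref{main1} applies. By Lyons and Sullivan \cite{LS}, a normal Riemannian cover with nonamenable deck group carries a nonconstant bounded harmonic function. Hence $\pi_1(M)$ is amenable.

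For a minimal hypersurface in nonnegative sectional curvature, the Gauss equation gives $\rho_0\leq\frac{n-1}n|A|^2$. So stability implies \eqref{formbound} with $\gamma=\frac{n-1}n$, and this is less than $\frac4{n-1}$ for $n\leq5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $X:M\to\mathbb R^N$ be the immersion. By Michael and Simon \cite{MS}, \eqref{Sobolev} holds, so Theorem \ref{main2} applies. As in \cite{CLY}, consider $H_t=t^{-n/2}e^{-|X|^2/4t}$. Minimality gives
$$(\partial_t-\Delta)H_t=\frac{|X^\perp|^2}{4t^2}H_t\geq0.$$
So $P_tH_{r^2}\leq H_{t+r^2}\leq t^{-n/2}$, and hence $\int f_{T,x}H_{r^2}\leq1$. Let $T\to\infty$. By \eqref{fT}, \eqref{limit} and Fatou's lemma, $c_0\int H_{r^2}\leq1$. Therefore $\vol\{|X|\leq r\}\leq Cr^n$ for all $r$.

A $\delta$-stable hypersurface satisfies \eqref{formbound} with $\gamma=\frac{n-1}{n\delta}$. This is less than $\frac4{n-1}$ when $\delta>\frac{(n-1)^2}{4n}$.

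Now let $\delta>\frac{n(n-2)}{4(n-1)}$, which is a stronger condition for $n\geq3$. We follow Schoen--Simon--Yau \cite{SSY}. By Simons' identity and the refined Kato inequality, $\phi=(|A|^2+\epsilon)^{\frac{n-2}{2n}}$ satisfies $\Delta\phi\geq-\frac{n-2}n|A|^2\phi$. The proof of Proposition \ref{caccioppoli} applies with $s=n$, because \eqref{threshold} is replaced by $\frac{4(n-1)}{n^2}>\frac{n-2}{n\delta}$. Using $\delta$-stability again and letting $\epsilon\to0$, we get
$$\int|A|^n\eta^2\leq C\int|A|^{n-2}|\nabla\eta|^2.$$
For $\xi\in C_c^\infty(M)$, the choice $\eta=|\xi|^{n/2}$ and H\"older's inequality give $\int|A|^n|\xi|^n\leq C\int|\nabla\xi|^n$. Since $M$ is conformally parabolic, $A=0$.
\end{proof}

\section{Appendix: proof of Proposition \ref{liyau}}\label{appendix}

Put $q=n-2$ and
$$v=\log u,\qquad\mu=\frac{\Delta u}u,\qquad y=|\nabla v|^2,\qquad\Phi=\sqrt{1+y},\qquad\kappa=\frac y{1+y}.$$
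Then $\Delta v=\mu-y$ and $\kappa y=y-\kappa$. Let $e_1=\nabla v/|\nabla v|$, or any unit vector where $\nabla v=0$. Put $a=\Hess v(e_1,e_1)$ and $b=|\Hess v(e_1,\cdot)|$. Then
$$|a|\leq b,\qquad|\nabla\Phi|^2=\kappa b^2,\qquad\Phi\langle\nabla\Phi,\nabla v\rangle=ya.$$
Let $dm$ be the measure with density $u\Phi^{q-2}$. Let $\eta\geq0$ be Lipschitz with compact support, and put
$$E=(1+|\mu|)\eta+\Phi|\nabla\eta|.$$
We write $\mathcal R$ for any quantity bounded in absolute value by $C(n)\int E(E+\eta y+\eta b)\,dm$.

Integrating $\diver(\eta^2\Phi^q\nabla u)$ gives
\begin{equation}\label{A1}
\int\eta^2ya\,dm=\mathcal R.
\end{equation}
The Bochner formula can be written as
$$\diver\left(\Hess v(\nabla v)-\Delta v\,\nabla v\right)=|\Hess v|^2-(\Delta v)^2+\Ric(\nabla v,\nabla v).$$
Integrating it against $\eta^2dm$, we obtain
$$\int\eta^2\left(|\Hess v|^2-\mu\Delta v+ya+(q-2)\kappa(b^2-a\Delta v)\right)dm\leq\int\eta^2Vy\,dm+\mathcal R.$$
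Here $-\kappa a\Delta v=ya-\kappa a(1+\mu)$, and
$$|\Hess v|^2\geq2b^2-a^2+\frac{(y+a-\mu)^2}{n-1}\geq\frac n{n-1}b^2+\frac{y^2+2ya-2\mu(y+a)}{n-1}.$$
We use \eqref{A1} to discard the multiples of $ya$. Recall that $V\geq0$ throughout \S\ref{proof2}, so $Vy\leq V\Phi^2$. This leaves
\begin{equation}\label{A2}
\int\eta^2\left(\Big(\frac n{n-1}+(q-2)\kappa\Big)b^2+\frac{y^2}{n-1}\right)dm\leq\int V\eta^2u\Phi^q+\mathcal R.
\end{equation}
Next apply \eqref{V} to $\eta\sqrt u\,\Phi^{q/2}$. This gives
\begin{equation}\label{A3}
\int V\eta^2u\Phi^q\leq\frac\gamma4\int\eta^2\left(y+y^2+2qya+q^2\kappa b^2\right)dm+\mathcal R=\frac\gamma4\int\eta^2\left(y^2+q^2\kappa b^2\right)dm+\mathcal R.
\end{equation}
Let $\epsilon_0=\frac1{n-1}-\frac\gamma4>0$. When \eqref{A3} is inserted into \eqref{A2}, the coefficient of $y^2$ becomes $\epsilon_0$. Since $\frac n{n-1}+q-2=\frac{q^2}{n-1}$, the coefficient of $b^2$ becomes
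$$(1-\kappa)\frac n{n-1}+\kappa q^2\epsilon_0\geq\epsilon_0.$$
Hence $\epsilon_0\int\eta^2(b^2+y^2)\,dm\leq\mathcal R$. By Young's inequality,
$$\int\eta^2\Phi^4\,dm\leq C\int E^2\,dm.$$
Finally take $\eta=\xi^{n/2}$, where $\xi$ has compact support, $0\leq\xi\leq1$ and $|\nabla\xi|\leq1$. Then
$$\int(\xi\Phi)^nu\leq C\int(\xi\Phi)^{n-2}(1+\mu^2)u.$$
H\"older's inequality gives $\int(\xi\Phi)^nu\leq C\int(1+|\mu|^n)u$. Letting $\xi\uparrow1$ completes the proof. \qed

\end{document}
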